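\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\CC{\mathcal{C}}
\def\TT{\mathcal{T}}
\def\Sl{\mathcal{S}}
\def\EE{\mathcal{E}}
\def\MM{\mathcal{M}}
\def\PP{\mathcal{P}}
\def\UU{\mathcal{U}}
\def\GG{\mathcal{G}}
\def\eps{\varepsilon}
\def\conn{\mathbin{\#}}
\def\minus{\smallsetminus}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Int}{int}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\gen}[1]{\langle #1\rangle}

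\begin{document}

\title[An obstruction for indefinite fillings]{A Fintushel--Stern obstruction for indefinite fillings and slice knots in exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Fintushel--Stern obstruction from definite fillings of Brieskorn spheres to fillings whose positive homology is carried by arbitrarily many disjoint $\pi_1$--null submanifolds of bounded complexity. We deduce that for every compact piece $Z$ of an exotic $\R^4$, the topologically slice knots have infinite rank modulo the knots that are smoothly slice in sums of copies of $Z$ and its mirror image. In particular, the group of topologically slice knots is not finitely generated under satellite operations, and the smooth and topological concordance groups relative to any topologically slice knot are different.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

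Fintushel and Stern's study of instantons on orbifolds \cite{FS} is one of the oldest ways to separate smooth from topological phenomena in dimension four. It shows that the Brieskorn sphere $-\Sigma(p,q,kpq-1)$ bounds no negative definite $4$-manifold $W$ with $H_1(W;\Z/2)=0$. The instantons in the proof have very little energy when $pq$ is large. This feature lies behind many independence results, for homology spheres \cite{Furuta}, topologically slice knots \cite{Endo}, Whitehead doubles \cite{HK} and more general satellites \cite{HP}.

The method has been extended in several directions, notably to the filtered instanton invariants of \cite{Daemi,NST}. In these arguments one cuts the $4$-manifold along rational homology spheres and asks that the remaining part be definite. The Chern--Simons invariants of the new boundary components prevent a small amount of energy from escaping, no matter how many such components there are.

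In this paper we prove an obstruction of the same strength when there is no homology sphere to cut along. We allow $b^+(W)$ to be arbitrarily large, as long as it is carried by disjoint submanifolds whose loops contract nearby. This is the situation that arises from exotic $\R^4$'s, where the relevant $3$-spheres are only topologically embedded.

Our proof keeps the outline of \cite{FS}, but relaxes the instanton equation by a finite-dimensional space of error terms, in the spirit of Taubes \cite{Taubes}. The relaxed equation no longer determines the energy of a solution. The main difficulty is to recover an energy bound that does not depend on the number of submanifolds.

\subsection{Applications}
Our principal application says that no compact part of an exotic $\R^4$ accounts for all topologically slice knots, even if it may be used any number of times and with both orientations.

\begin{theorem}\label{thm:rank}
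For every compact piece $Z$ of an exotic $\R^4$, the group $\TT/\Sl_Z$ has infinite rank. Moreover, there is a single sequence $K_1,K_2,\dots$ of Whitehead doubles of torus knots such that, for every $Z$, some tail of the sequence is linearly independent in $\TT/\Sl_Z$.
\end{theorem}

Here $\TT$ is the subgroup of topologically slice knots in the smooth concordance group $\CC$. By an \emph{exotic $\R^4$} we mean any oriented smooth manifold homeomorphic to $\R^4$, and a \emph{compact piece} of it is a compact connected smooth submanifold of codimension zero. A knot in $\partial D^4$ is \emph{slice in} a $4$-manifold $N$ if, for some smoothly embedded $D^4\subset\Int N$, it bounds a smooth properly embedded disk in $\Int N\minus\Int D^4$. We write $\overline Z$ for $Z$ with the opposite orientation, and set
\[
Z_\ell=\#^\ell(Z\conn\overline Z),\qquad
\Sl_Z=\{[K]\in\CC \mid K\text{ is slice in }Z_\ell\text{ for some }\ell\geq1\}.
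\]
Then $\Sl_Z$ is a subgroup of $\CC$. It lies in $\TT$, because $Z_\ell$ embeds topologically in $S^4$. Conversely, the $0$--trace $X_0(R)$ of a topologically slice knot $R$ is a compact piece of an exotic $\R^4$ (see \cite[Section 9.4]{GS}), and $R\in\Sl_{X_0(R)}$. So $\TT$ is the union of the subgroups $\Sl_Z$.

For $Z=D^4$, the independence of a sequence of such Whitehead doubles is the theorem of Hedden and Kirk \cite{HK}. Let $\Wh_{p,q}$ denote the positive untwisted Whitehead double of the torus knot $T_{p,q}$, which is topologically slice by \cite{FQ}. To our knowledge, it was not known whether $\Sl_Z\neq\TT$ even for $Z=X_0(\Wh_{2,3})$. Theorem \ref{thm:rank} comes from the following statement, proved in Section \ref{sec:examples}.

\begin{proposition}\label{prop:whitehead}
One can assign a number $n(Z)$ to each compact piece $Z$ of an exotic $\R^4$, and a number $n(K)$ to each knot $K$, with the following property. If $p,q\geq2$ are coprime, $pq>\max\{n(Z),n(K_1),\dots,n(K_m)\}$, and
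\[
c\Wh_{p,q}+c_1K_1+\dots+c_mK_m\in\Sl_Z
\]
for integers $c,c_1,\dots,c_m$, then $c=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Choose odd integers $3\leq q_1<q_2<\cdots$ inductively so that the knots $K_j=\Wh_{2,q_j}$ satisfy $2q_j>n(K_i)$ for all $i<j$. Consider a linear relation in $\TT/\Sl_Z$ among those $K_j$ with $2q_j>n(Z)$. By Proposition \ref{prop:whitehead}, it has no last nonzero coefficient.
\end{proof}

We record three consequences. They use two elementary facts: a boundary sum of compact pieces is a compact piece of the end sum, and a boundary sum embeds in the interior of the corresponding connected sum.

Satellite operators produce a great deal of structure in $\CC$ from few knots; see for example \cite{CHL}. Call a pattern $P$ \emph{slice} if the satellite $P(U)$ of the unknot is smoothly slice. Slice patterns act on $\TT$, and one may ask whether $\TT$ is finitely generated with respect to this action.

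\begin{theorem}\label{thm:satellite}
Let $R_1,\dots,R_m$ be topologically slice knots, and let $H\subset\TT$ be the smallest subgroup that contains them and is preserved by every slice pattern. Then $\TT/H$ has infinite rank.
\end{theorem}

\begin{proof}
Let $Z$ be the boundary sum of the $X_0(R_i)$, so that $R_i\in\Sl_Z$. By Theorem \ref{thm:rank}, it suffices to show that $\Sl_Z$ is preserved by a slice pattern $P$. Suppose $K$ bounds a disk in $Z_\ell\minus\Int D^4$. The intersection form of $Z_\ell$ vanishes, so the disk induces the $0$--framing on $K$. Its tubular neighborhood is then a $4$-ball in whose boundary $P(K)$ appears as $P(U)$. Hence $P(K)$ bounds a disk in that neighborhood.
\end{proof}

Krushkal and Stees \cite{KS} recently introduced concordance relative to a knot $R$. A knot is \emph{slice relative to $R$} if it bounds a disk after $0$--framed $2$-handles are attached to $D^4$ along finitely many split copies of $R$ and $-R$. The quotient by such knots is the relative concordance group, which has a smooth version $\CC_R^{\mathrm{sm}}$ and a locally flat version $\CC_R^{\mathrm{top}}$. They study the latter through Seifert forms, and leave the smooth theory open.

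\begin{theorem}\label{thm:relative}
For every topologically slice knot $R$, the kernel of the map $\CC_R^{\mathrm{sm}}\to\CC_R^{\mathrm{top}}$ has infinite rank.
\end{theorem}

\begin{proof}
Put $Z=X_0(R)$. A knot that is smoothly slice relative to $R$ lies in a $3$-ball in the boundary of a boundary sum of copies of $Z$ and $\overline Z$, and bounds a disk in that sum. Attaching a collar and thickening the $3$-ball inside it shows that the knot belongs to $\Sl_Z$. Thus the image of $\TT$ in $\CC_R^{\mathrm{sm}}$ surjects onto $\TT/\Sl_Z$. This image lies in the kernel.
\end{proof}

Call an exotic $\R^4$ \emph{bounded} if it embeds with compact closure in some exotic $\R^4$. Gompf \cite{Gompf} introduced infinite end sums, and Freedman and Taylor \cite{FT} constructed a universal $\R^4$, in which every exotic $\R^4$ embeds. The usual measures of size, namely embeddability in definite manifolds and Taylor's invariant \cite{Taylor}, need not separate the universal $\R^4$ from an infinite end sum of one bounded exotic $\R^4$ and its mirror image. Slice knots always do.

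\begin{theorem}\label{thm:universal}
Let $E$ be an end sum of countably many copies of finitely many bounded exotic $\R^4$'s and their mirror images. Then $\Wh_{p,q}$ is not slice in $E$ when $pq$ is large. In particular, the universal $\R^4$ does not embed in $E$.
\end{theorem}

\begin{proof}
Enclose each of the finitely many summands in a compact piece, and let $Z$ be the boundary sum of these pieces. A compact subset of $E$ embeds in a finite boundary sum of copies of $Z$ and $\overline Z$, and hence in some $Z_\ell$. So a knot that is slice in $E$ lies in $\Sl_Z$, and Proposition \ref{prop:whitehead} applies. The universal $\R^4$ contains the $0$--trace of every topologically slice knot, so all such knots are slice in it.
\end{proof}

\begin{remark}
In general $Z$ cannot be enclosed in a smooth rational homology sphere. A compact piece with such a boundary is a rational homology ball. If it contained $X_0(\Wh_{2,3})$, then $\Wh_{2,3}$ would be slice in its double, contradicting $\tau(\Wh_{2,3})=1$ \cite{Hedden,OS}. This is why cutting along homology spheres does not prove Theorem \ref{thm:rank}.
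\end{remark}

Our argument has two limitations. It needs $R$ to be topologically slice in Theorem \ref{thm:relative}, and we have not computed any of the thresholds $n(Z)$.

\begin{question}
Is $\CC_R^{\mathrm{sm}}\to\CC_R^{\mathrm{top}}$ non-injective for every knot $R$?
\end{question}

\begin{question}
Is $\Wh_{2,5}$ smoothly slice relative to $\Wh_{2,3}$?
\end{question}

\subsection{Statement of the main theorem.}
From now on manifolds are smooth and oriented unless we say otherwise. For a compact $4$-manifold $C$, let $b^+(C)$ be the largest dimension of a subspace of $H_2(C;\Q)$ on which the intersection form is positive definite, and define $b^-(C)$ similarly. The form is allowed to be degenerate.

\begin{definition}
A \emph{block} is a pair $(B,C)$ of compact connected $4$-manifolds such that $C\subset\Int B$ and the map $\pi_1(C)\to\pi_1(B)$ is trivial. We say that $b^+(W)$ is \emph{carried by} the blocks $(B_1,C_1),\dots,(B_m,C_m)$ if the $B_i$ have pairwise disjoint orientation-preserving embeddings in $\Int W$, and
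\[
b^+(W)=b^+(C_1)+\dots+b^+(C_m).
\]
The same block may appear many times in the list.
\end{definition}

We orient Brieskorn spheres as links of singularities.

\begin{theorem}\label{thm:main}
One can assign a number $n(B,C)$ to each block so that the following holds. Let $p,q\geq2$ be coprime and let $k\geq1$. Suppose $W$ is a compact connected $4$-manifold with
\[
\partial W=-\Sigma(p,q,kpq-1)\qquad\text{and}\qquad H_1(W;\Z/2)=0.
\]
If $b^+(W)$ is carried by blocks $(B_1,C_1),\dots,(B_m,C_m)$, where $m\geq1$, then
\[
pq\leq\max_i\, n(B_i,C_i).
\]
\end{theorem}

The bound is a maximum and not a sum, so it is independent of $m$. No assumption is made on the $3$-manifolds $\partial B_i$ and $\partial C_i$.

\subsection*{Organization}
Section \ref{sec:prelim} recalls the orbifold of Fintushel and Stern. Section \ref{sec:blocks} contains the estimates on a single block, which are the heart of the argument. In Section \ref{sec:equation} we introduce the relaxed equation, show that its moduli space is compact and count the reducible solutions. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Proposition \ref{prop:whitehead} in Section \ref{sec:examples}.

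\section{Preliminaries on orbifold instantons}\label{sec:prelim}

We refer to \cite{DK} for gauge theory and to \cite{FS} for its orbifold version. Let $W$ be as in Theorem \ref{thm:main}, and put
\[
r=kpq-1,\qquad a=pqr,\qquad\Sigma=\Sigma(p,q,r).
\]
Note that $r>\max\{p,q\}$, and that $H_1(W;\Z)$ is finite of odd order.

The homology sphere $\Sigma$ is the circle bundle of an orbifold line bundle of degree $-1/a$ over $S^2(p,q,r)$. The disk bundle $M$ is a negative definite orbifold with boundary $\Sigma$ and three isolated cone points, of orders $p$, $q$ and $r$. Let
\[
X=M\cup_\Sigma W.
\]
The pullback of the line bundle to $M$ is tautologically trivial over $\Sigma$. Extending it trivially over $W$ gives an orbifold line bundle $L$ on $X$. Its rational Chern class $e$ is supported in $M$ and satisfies $e^2=-1/a$. We work with the $SO(3)$ bundle $V=L\oplus\R$. For $y\in H^2(W,\Sigma;\Z)$, let $L_y$ be the corresponding line bundle, pulled back from $X/M=W/\Sigma$.

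\begin{lemma}\label{le:topology}
The orbifold $X$ has the following properties.
\begin{enumerate}
\item $b_1(X)=0$, $b^+(X)=b^+(W)$, and every homomorphism $\pi_1^{\mathrm{orb}}(X)\to\Z/2$ is trivial.
\item Every orbifold line bundle on $X$ is isomorphic to $L^j\otimes L_y$ for a unique pair $(j,y)\in\Z\times H^2(W,\Sigma;\Z)$. Its Chern class has square $-j^2/a+y^2$.
\item The torsion subgroup of $H^2(W,\Sigma;\Z)$ has odd order. For each torsion class $y$, we have $(L\otimes L_y)\oplus\R\cong V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classifying space of the orbifold $M$ is $\Sigma\times_{S^1}ES^1$. It fibers over $BS^1$ with fiber a homology sphere, so its first homology vanishes and its second cohomology is freely generated by $c_1(L)$. Parts (1) and (2) follow from the Mayer--Vietoris sequence along $\Sigma$.

The torsion of $H^2(W,\Sigma;\Z)\cong H^2(W;\Z)$ is isomorphic to $H_1(W;\Z)$, so it has odd order. For a torsion class $y$, the bundle $L_y\oplus\R$ over $W/\Sigma$ therefore has $w_2=0$ and $p_1=y^2=0$. As $H^4(W/\Sigma;\Z)\cong\Z$, it is trivial by the Dold--Whitney classification \cite{DW}. A trivialization, glued to the identity over $M$, gives the isomorphism in (3).
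\end{proof}

We identify $\mathfrak{so}(V)$ with $V$ by the cross product. The curvature of a connection $A$ is then a $V$--valued $2$-form with $d_A\nabla_As=F_A\times s$. Unmarked norms are $L^2$ norms. For any orbifold metric, the Chern--Weil formula reads
\begin{equation}\label{eq:CW}
\norm{F_A^-}^2-\norm{F_A^+}^2=-4\pi^2e^2=\frac{4\pi^2}{a}.
\end{equation}

Connections are of Sobolev class $L^2_3$, and $\GG$ is the group of all $L^2_4$ automorphisms of the $SO(3)$ bundle $V$. Suppose $A$ is \emph{reducible}, meaning that its stabilizer in $\GG$ is nontrivial. Then its holonomy lies in a copy of $O(2)$, and hence in $SO(2)$ by Lemma \ref{le:topology}(1). By \eqref{eq:CW} it is not flat. So $A$ has a parallel unit section $u$, unique up to sign, and its stabilizer is the circle of rotations about $u$.

We need two known results.

\begin{lemma}[\cite{FS}]\label{le:index}
The operator $d_A^*\oplus d_A^+$ on $V$--valued $1$-forms has index $1-3b^+(W)$.
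\end{lemma}

For negative definite $W$, the index is the Fintushel--Stern invariant $R(p,q,kpq-1)$, which equals $1$; see also \cite{NZ}. Since $V$ is trivial over $W$, the manifold $W$ enters the index formula only through the term $-3(1-b_1+b^+)$. This gives the general case.

\begin{lemma}[\cite{Uhlenbeck}]\label{le:uhlenbeck}
There is an absolute constant $\eps_0\in(0,1)$ with the following property. Each point of a Riemannian $4$-manifold is the center of arbitrarily small balls $U'\Subset U$ such that every $SO(3)$ connection $A$ on $U$ with $\norm{F_A}^2<\eps_0$ is gauge equivalent to $d+\alpha$, where
\[
d^*\alpha=0,\qquad\norm{\alpha}_{L^3_1(U')}\leq c\big(\norm{F_A}_{L^2(U)}+\norm{F_A^+}_{L^3(U)}\big)
\]
and $c$ is independent of $A$.
\end{lemma}

Indeed, a small ball is nearly Euclidean after rescaling, and Uhlenbeck's theorem gives a Coulomb gauge with $\norm{\alpha}_{L^4}\leq c\norm{F_A}$. One then applies the $L^3$ estimate for $d^*\oplus d^+$ to $\chi\alpha$, for a cutoff function $\chi$. The quadratic term is at most $c\norm{\alpha}_{L^4}\norm{\chi\alpha}_{L^3_1}$, and is absorbed when $\eps_0$ is small.

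\section{Almost parallel sections on a block}\label{sec:blocks}

Fix a block $(B,C)$ and a Riemannian metric on $B$ for which $C$ has volume one. In this section $A$ is a connection on an oriented Euclidean rank three bundle $V$ over $B$, and
\[
\eps=\norm{F_A}_{L^2(B)}.
\]
The letter $c$ denotes constants that depend only on the block and on choices made once for that block. The same applies to the phrase ``$\eps$ is small''.

\subsection{The low eigenspace}
Consider the quadratic form $\int_C|\nabla_As|^2$ on $L^2_1(C;V)$. It defines the operator $\nabla_A^*\nabla_A$ with Neumann boundary conditions. Denote its eigenvalues by $0\leq\lambda_1\leq\lambda_2\leq\cdots$. They depend continuously on $A$. Let $s_1,s_2,\dots$ be $L^2$--orthonormal eigensections.

\begin{lemma}\label{le:gap}
If $\lambda_j\leq1$ and $i\leq j$, then
\begin{equation}\label{eq:gram}
\norm{s_j}_{L^\infty}\leq c\qquad\text{and}\qquad\norm{\gen{s_i,s_j}-\delta_{ij}}_{L^2(C)}\leq c\sqrt{\lambda_j}.
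\end{equation}
Moreover, there is $\lambda_*\in(0,1]$ such that $\lambda_4\geq\lambda_*$ for every $A$.
\end{lemma}

\begin{proof}
By Kato's inequality, $|s_j|$ is a weak subsolution of the scalar Neumann problem. That is, $\int_C\gen{d|s_j|,d\phi}\leq\int_C|s_j|\phi$ for all nonnegative $\phi\in L^2_1(C)$. Moser iteration gives the first bound, with a constant independent of $A$.

The function $\gen{s_i,s_j}$ has mean $\delta_{ij}$, and its derivative has $L^2$ norm at most $c\sqrt{\lambda_j}$. The second bound is thus the Poincar\'e inequality on the connected manifold $C$.

Finally, $V$ has rank three. So at each point the Gram matrix of $s_1,\dots,s_4$ is singular, and has distance at least one from the identity. If $\lambda_4\leq1$, then \eqref{eq:gram} gives $1\leq c\sqrt{\lambda_4}$.
\end{proof}

The next lemma is the only place where we use the condition on fundamental groups. The linear dependence of $\sqrt{\lambda_3}$ on $\eps$ will be important.

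\begin{lemma}\label{le:low}
If $\eps$ is small, then $\lambda_3\leq c\eps^2$.
\end{lemma}

\begin{proof}
By continuity we may assume that $A$ is smooth. Fix a locally finite cover of $\Int B$ by small geodesically convex balls $U_\alpha\Subset\Int B$. Let $I$ be the finite set of indices for which $U_\alpha$ meets $C$. We arrange that these balls lie in a neighborhood that deformation retracts onto $C$. The argument uses only finitely many balls, chosen independently of $A$.

We first find a good frame on each $U=U_\alpha$, by averaging over centers as in \cite{IL}. Identify $U$ with a Euclidean ball using normal coordinates. For $y\in U$, let $\sigma^y$ be an oriented orthonormal frame that is parallel along the rays from $y$. The radial gauge formula gives
\[
|\nabla_A\sigma^y|(x)\leq c\int_0^1|F_A|\big(tx+(1-t)y\big)\,dt.
\]
For each $t$, the integral of $|F_A|^2(tx+(1-t)y)$ over $U\times U$ is at most $c\eps^2$. To see this, change variables in $x$ if $t\geq1/2$, and in $y$ otherwise. Hence some choice of $y$ gives a frame $\sigma_\alpha$ with
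\begin{equation}\label{eq:frame}
\norm{\nabla_A\sigma_\alpha}_{L^2(U_\alpha)}\leq c\eps.
\end{equation}

Write $\sigma_\beta=\sigma_\alpha g_{\alpha\beta}$ on $U_\alpha\cap U_\beta$. By \eqref{eq:frame}, $\norm{dg_{\alpha\beta}}\leq c\eps$. The Poincar\'e inequality on the convex set $U_\alpha\cap U_\beta$ then gives constants $k_{\alpha\beta}=k_{\beta\alpha}^{-1}\in SO(3)$ with $\norm{g_{\alpha\beta}-k_{\alpha\beta}}\leq c\eps$. Integrating the cocycle identity over a nonempty triple intersection, we obtain
\begin{equation}\label{eq:cocycle}
|k_{\alpha\beta}k_{\beta\gamma}k_{\gamma\alpha}-1|\leq c\eps.
\end{equation}

Let $\Gamma$ be the graph spanned by $I$ in the nerve of the cover. It is connected because $C$ is. Fix a spanning tree, and multiply the frames by constant matrices so that $k_{\alpha\beta}=1$ on its edges. Each remaining edge determines a loop in $\Gamma$. Under the identification of the fundamental group of the nerve with $\pi_1(B)$, this loop comes from $\pi_1(C)$, so it is trivial. It can therefore be contracted across a fixed finite sequence of triangles of the nerve. By \eqref{eq:cocycle}, each triangle changes the product of the matrices $k$ along the loop by at most $c\eps$. We conclude that $|k_{\alpha\beta}-1|\leq c\eps$ on every edge of $\Gamma$, and so
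\begin{equation}\label{eq:overlap}
\norm{\sigma_\alpha-\sigma_\beta}_{L^2(U_\alpha\cap U_\beta)}\leq c\eps\qquad\text{for }\alpha,\beta\in I.
\end{equation}

Regard the frames as linear maps $\R^3\to V$, and put $\sigma=\sum_{\alpha\in I}\rho_\alpha\sigma_\alpha$ for a fixed partition of unity on $C$. On $C\cap U_\beta$ we have
\[
\sigma-\sigma_\beta=\sum_\alpha\rho_\alpha(\sigma_\alpha-\sigma_\beta),\qquad
\nabla_A\sigma=\sum_\alpha\rho_\alpha\nabla_A\sigma_\alpha+\sum_\alpha d\rho_\alpha\otimes(\sigma_\alpha-\sigma_\beta).
\]
By \eqref{eq:frame} and \eqref{eq:overlap}, every unit vector $v\in\R^3$ satisfies $\norm{\nabla_A(\sigma v)}\leq c\eps$ and $\norm{\sigma v}\geq1-c\eps$ on $C$. The lemma follows from the min-max principle.
\end{proof}

When $\lambda_3<\lambda_*/2$, we define $\EE_A$ to be the span of $s_1,s_2,s_3$. By Lemma \ref{le:gap}, this space depends only on $A$, and it is equivariant under gauge transformations.

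It also depends smoothly on $A$. The quadratic form is polynomial in $A$ and has the fixed domain $L^2_1(C;V)$. The projection $\Pi_A$ onto $\EE_A$ and the operator $\nabla_A^*\nabla_A\Pi_A$ are contour integrals of the resolvent over the circle of radius $\lambda_*/2$. Both are therefore smooth in $A$ as maps $L^2\to L^2_1$. Applying interior elliptic regularity twice shows that $\Pi_A$ is smooth in $A$ as a map into $L^2_3$ sections over any compact subset of $\Int C$.

\subsection{The local energy inequality}
Choose $b=b^+(C)$ classes in $H_2(C;\Z)$ that span a positive definite subspace. Let $\omega_1,\dots,\omega_b$ be Poincar\'e dual closed $2$-forms with compact support in $\Int C$, and let $\PP$ be their real span. Every nonzero $\omega\in\PP$ satisfies
\[
\norm{\omega^+}^2-\norm{\omega^-}^2=\int\omega\wedge\omega>0.
\]
Since $\PP$ is finite dimensional, there is $\theta_0\in(0,1)$ with
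\begin{equation}\label{eq:theta}
\norm{\omega^-}\leq\theta_0\norm{\omega^+}\qquad\text{and}\qquad\norm{\omega}_{L^\infty}\leq c\norm{\omega}\qquad\text{for all }\omega\in\PP.
\end{equation}

An exact $2$-form pairs trivially with $\PP$. The following lemma is a nonabelian version of this fact.

\begin{lemma}\label{le:stokes}
If $\eps$ is small, then $s_1,s_2,s_3$ span the fiber of $V$ at some point, and
\[
\Big|\int_C\gen{F_A,s_j}\wedge\omega\Big|\leq c\eps^2\norm{\omega}\qquad\text{for }j=1,2,3\text{ and }\omega\in\PP.
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{le:gap} and \ref{le:low}, the sections $s_1,s_2,s_3$ are uniformly bounded, $\norm{\nabla_As_j}\leq c\eps$, and their Gram matrix $G$ satisfies $\norm{G-1}\leq c\eps$. We use only these facts, so by symmetry we may take $j=3$.

Let $\mu=\gen{s_1\times s_2,s_3}$, and let $\bar\mu$ be its mean over $C$. As $\norm{d\mu}\leq c\eps$, we have $\norm{\mu-\bar\mu}\leq c\eps$. Together with $\mu^2=\det G$, this gives $|\bar\mu^2-1|\leq c\eps$. So $|\bar\mu|\geq1/2$, which proves the first claim. Next, the vector identity
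\[
\mu s_3=\gen{s_3,s_1}\,s_2\times s_3+\gen{s_3,s_2}\,s_3\times s_1+\gen{s_3,s_3}\,s_1\times s_2
\]
shows that
\begin{equation}\label{eq:cross}
\norm{\bar\mu s_3-s_1\times s_2}\leq c\eps.
\end{equation}

We also have $d\gen{\nabla_As_1,s_2}=\gen{F_A,s_1\times s_2}-\gen{\nabla_As_1\wedge\nabla_As_2}$. Since $\omega$ is closed and compactly supported, Stokes' theorem gives
\[
\Big|\int_C\gen{F_A,s_1\times s_2}\wedge\omega\Big|=\Big|\int_C\gen{\nabla_As_1\wedge\nabla_As_2}\wedge\omega\Big|\leq c\eps^2\norm{\omega}.
\]
By \eqref{eq:cross} and the Cauchy--Schwarz inequality, replacing $s_1\times s_2$ with $\bar\mu s_3$ changes the first integral by at most $c\eps^2\norm{\omega}$.
\end{proof}

We regard an element $h=\sum_{j=1}^3\eta_j\otimes s_j$ of $\PP\otimes\EE_A$ as a $V$--valued $2$-form, extended by zero outside $C$. Write $[h]^2=\sum_j\norm{\eta_j}^2$.

\begin{proposition}\label{prop:local}
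There is $\kappa(B,C)\in(0,\eps_0)$ such that the following hold whenever $0<\kappa\leq\kappa(B,C)$ and $\norm{F_A}_{L^2(B)}^2<\kappa$.
\begin{enumerate}
\item $\theta_0^2\leq1-\kappa$, and $\sqrt\kappa\,\norm{\omega_j}<2\pi$ for $j=1,\dots,b$.
\item The space $\EE_A$ is defined, and its sections span the fiber of $V$ at some point.
\item Every $h\in\PP\otimes\EE_A$ satisfies $[h]\leq2\norm{h^+}$.
\item If $F_A^+=h^+$ on $B$ for some $h\in\PP\otimes\EE_A$, then
\[
\norm{F_A^+}^2_{L^2(B)}\leq(1-\kappa)\norm{F_A^-}^2_{L^2(B)}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) holds for small $\kappa$, and so does (2), by Lemmas \ref{le:low} and \ref{le:stokes}. The estimate on the Gram matrix and \eqref{eq:theta} give
\[
\Big|\,\norm{h^\pm}^2-\sum_j\norm{\eta_j^\pm}^2\Big|\leq c\eps[h]^2.
\]
Since $\sum_j\norm{\eta_j^+}^2\geq[h]^2/2$, this proves (3) for small $\eps$. Fix $\theta_1$ and $\theta_2$ with $\theta_0<\theta_1<\theta_2<1$. The same estimate shows that $\norm{h^-}\leq\theta_1\norm{h^+}$ for small $\eps$.

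Now suppose $F_A^+=h^+$. Put $x=\norm{F_A^+}_{L^2(B)}=\norm{h^+}$ and $y=\norm{F_A^-}_{L^2(B)}$. We may assume $x>0$. By Lemma \ref{le:stokes} and part (3),
\[
x^2-\int_B\gen{F_A^-,h^-}=\int_B\gen{F_A\wedge h}\leq c\eps^2x.
\]
Hence $x\leq\theta_1y+c\eps^2$. As $\eps\leq x+y$, it follows that
\[
(1-c\eps)\,x\leq(\theta_1+c\eps)\,y.
\]
So $x\leq\theta_2y$ when $\eps$ is small. Part (4) holds once we also require $\kappa(B,C)\leq1-\theta_2^2$.
\end{proof}

\begin{definition}\label{def:n}
For each block, fix a metric, forms $\omega_j$ and a constant $\kappa(B,C)$ as above. Set
\[
n(B,C)=\frac{8\pi^2}{\kappa(B,C)^2}.
\]
\end{definition}

\section{The relaxed instanton equation}\label{sec:equation}

We return to the orbifold $X$. In this section and the next, we assume that $b^+(W)$ is carried by $(B_1,C_1),\dots,(B_m,C_m)$ and that the conclusion of Theorem \ref{thm:main} fails. With $\kappa=\min_i\kappa(B_i,C_i)$, this says that $pq>8\pi^2/\kappa^2$, or equivalently
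\begin{equation}\label{eq:assume}
\frac{8\pi^2}{a\kappa}<\frac{\kappa}{r}.
\end{equation}

Give $X$ an orbifold metric that restricts to the chosen metric on each $B_i$. Let $\PP_i$ be the space of closed forms chosen on the $i$th block, and let $\PP_X=\bigoplus_i\PP_i$. The summands have disjoint supports. So $\PP_X$ maps isomorphically onto a maximal positive definite subspace of $H^2(X;\R)$, and Proposition \ref{prop:local}(1) gives
\begin{equation}\label{eq:thetaX}
\norm{\omega^-}^2\leq(1-\kappa)\norm{\omega^+}^2\qquad\text{for }\omega\in\PP_X.
\end{equation}

Let $\UU$ be the open, gauge invariant set of connections on $V$ with $\norm{F_A}^2<\kappa$. For $A\in\UU$, Proposition \ref{prop:local} applies on every block and provides spaces $\EE_{A,i}$. Define
\[
H_A=\Big\{h^+\ \Big|\ h\in\bigoplus_{i=1}^m\PP_i\otimes\EE_{A,i}\Big\}\subset L^2_2(X;\Lambda^+\otimes V).
\]
By Proposition \ref{prop:local}(3), these spaces form a smooth $\GG$--equivariant vector bundle of rank $3b^+(W)$ over $\UU$. Our moduli space is
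\[
\MM=\{A\in\UU\mid F_A^+\in H_A\}/\GG.
\]

\subsection{Compactness}
If a connection on $V$ satisfies $\norm{F_A^+}^2\leq(1-\kappa)\norm{F_A^-}^2$, then $\kappa\norm{F_A^-}^2\leq4\pi^2/a$ by \eqref{eq:CW}. Using \eqref{eq:assume}, we obtain
\begin{equation}\label{eq:energy}
\norm{F_A}^2\leq\frac{8\pi^2}{a\kappa}<\frac\kappa r.
\end{equation}

\begin{proposition}\label{prop:compact}
Every $[A]\in\MM$ satisfies \eqref{eq:energy}, and $\MM$ is compact.
\end{proposition}

\begin{proof}
The form $F_A^+$ vanishes outside the blocks. Summing Proposition \ref{prop:local}(4) over the disjoint sets $B_i$ gives $\norm{F_A^+}^2\leq(1-\kappa)\norm{F_A^-}^2$, with no loss depending on $m$. This proves \eqref{eq:energy}.

In the rest of the proof, bounds may depend on $X$ but not on $A$. Passing to an orbifold chart multiplies the energy by at most $r$. By \eqref{eq:energy}, the energy in every chart is less than $\kappa<\eps_0$, so Lemma \ref{le:uhlenbeck} applies near every point. Write $F_A^+=h^+$. The form $h$ is uniformly bounded, by Proposition \ref{prop:local}(3) and \eqref{eq:gram}. So the local connection forms $\alpha$ are bounded in $L^3_1\subset L^{12}$. They satisfy
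\[
d^*\alpha=0,\qquad d^+\alpha=h^+-(\alpha\wedge\alpha)^+,
\]
and are therefore bounded in $L^6_1$ on smaller balls.

Suppose $\alpha$ is bounded in $L^6_l$ for some $l\geq1$. The sections that occur in $h$ are uniformly bounded and solve $\nabla_A^*\nabla_As=\lambda s$ with $\lambda\leq1$. They are thus bounded in $L^6_{l+1}$ on smaller balls near the supports of the forms in $\PP_X$. The equation above then bounds $\alpha$ in $L^6_{l+1}$.

By induction, $A$ is gauge equivalent to a smooth connection, and each $|\nabla_A^lF_A|$ is bounded on $X$ independently of $[A]$. These bounds are gauge invariant, so the Coulomb gauges at the cone points need not be equivariant. Using radial gauges, which are equivariant, and patching as in \cite[Section 4.4]{DK}, every sequence in $\MM$ has a subsequence that converges smoothly up to gauge. The limit satisfies \eqref{eq:energy}, so it lies in $\UU$. It solves the equation by the continuity of $A\mapsto H_A$.
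\end{proof}

\subsection{Reducible solutions}
Let $A\in\UU$ be reducible, with parallel unit section $u$. Then $V=L'\oplus\R u$ and $F_A=fu$, where $f$ is a closed $2$-form. We orient $L'$ so that $[f]=2\pi c_1(L')$.

The stabilizer $S^1$ acts on the three-dimensional space $\EE_{A,i}$ and fixes the restriction of $u$. The action is nontrivial by Proposition \ref{prop:local}(2), so the fixed subspace is exactly $\R u$. The fixed subspace of $H_A$ is therefore $\PP_X^+u$, where $\PP_X^+=\{\omega^+\mid\omega\in\PP_X\}$. On reducible connections our equation thus becomes linear:
\begin{equation}\label{eq:abelian}
f^+\in\PP_X^+.
\end{equation}

\begin{proposition}\label{prop:reducible}
The number of reducible points of $\MM$ is finite and odd.
\end{proposition}

\begin{proof}
Let $\mathcal H^-$ be the space of harmonic anti-self-dual forms. Equation \eqref{eq:abelian} says that the closed form $f$ lies in $\PP_X+\mathcal H^-$. The two summands are positive and negative definite of complementary dimensions, so $\PP_X\oplus\mathcal H^-\to H^2(X;\R)$ is an isomorphism. Since $b_1(X)=0$, each orbifold line bundle has exactly one solution of \eqref{eq:abelian} up to gauge. It remains to decide which line bundles contribute to $\MM$.

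Suppose $L'=L^j\otimes L_y$ contributes. If $\omega$ is one of the chosen basis forms on a block, then $\int f\wedge\omega\in2\pi\Z$. This integral has absolute value at most $\sqrt\kappa\,\norm{\omega}<2\pi$, so it vanishes. As $e$ is supported in $M$, the class $y$ is orthogonal to $\PP_X$. Hence the integer $y^2$ is at most zero, with equality only if $y$ is torsion. Comparing Pontryagin numbers gives
\[
-\frac{j^2}{a}+y^2=-\frac1a.
\]
Since $a>1$, this forces $y^2=0$ and $j=\pm1$. Changing the sign of $u$ inverts $L'$, so there is a unique choice of $u$ for which $j=1$.

Conversely, let $L'=L\otimes L_y$ with $y$ torsion. By Lemma \ref{le:topology}(3), the solution of \eqref{eq:abelian} on $L'$ defines a connection on $V$. Write $f^+=\omega^+$ with $\omega\in\PP_X$. As $[f]=2\pi e$, we have $\int f\wedge\omega=0$. So by \eqref{eq:thetaX},
\[
\norm{f^+}^2=\int\gen{f^-,\omega^-}\leq\sqrt{1-\kappa}\,\norm{f^-}\,\norm{f^+}.
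\]
Thus \eqref{eq:energy} holds, and the connection lies in $\UU$.

The reducible points therefore correspond bijectively to the torsion classes $y$. Their number is odd by Lemma \ref{le:topology}(3).
\end{proof}

\section{Proof of the obstruction}\label{sec:proof}

It remains to turn $\MM$ into a compact $1$-manifold. Since $\MM$ is already compact, abstract perturbations as in \cite{Donaldson} suffice.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We keep the assumption \eqref{eq:assume} and derive a contradiction. The space $\MM$ is the zero set, modulo $\GG$, of the equivariant section
\[
\Phi(A)=[F_A^+]\in L^2_2(X;\Lambda^+\otimes V)/H_A
\]
of a Hilbert bundle over $\UU$. At a zero $A$, extend $F_A^+$ to a local section of the bundle $H$, and let $K_A$ be the derivative of this section. The linearization of $\Phi$ is
\[
\alpha\longmapsto[d_A^+\alpha-K_A\alpha].
\]
The operator $K_A$ is bounded into $L^2_3$, so it is compact as a map into $L^2_2$. Passing to the quotient by $H_A$ raises the index by $3b^+(W)$. By Lemma \ref{le:index}, the linearization on the slice $\ker d_A^*$ is Fredholm. Its index is $1$ when $A$ is irreducible and $2$ when $A$ is reducible.

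Suppose $A$ is reducible. A neighborhood of $[A]$ is the quotient of a ball in the slice by $S^1$. After an equivariant trivialization, $\Phi$ becomes an $S^1$--equivariant map $\phi$ from this ball to a Hilbert space. We take the ball small enough that $\phi$ is Fredholm and proper on its closure. The slice and the target each split into a fixed part and a part of weight one.

By \eqref{eq:abelian}, the derivative of $\phi$ on the fixed part is
\[
\ker d^*\longrightarrow L^2_2(X;\Lambda^+)/\PP_X^+,\qquad\alpha\longmapsto[d^+\alpha].
\]
If $d^+\alpha=\omega^+$ with $\omega\in\PP_X$, then $\omega-d\alpha$ is anti-self-dual. So $[\omega]^2\leq0$ and $\omega=0$. Then $\alpha$ is harmonic, and vanishes because $b_1(X)=0$. The displayed map has index zero, so it is an isomorphism. On the part of weight one, the derivative is therefore complex linear of complex index one.

Let $\psi$ be the orthogonal projection onto the kernel of the derivative, followed by a complex linear surjection onto an invariant complement of its image. Replace $\phi$ with $\phi+\chi\psi$, where $\chi$ is an invariant cutoff function equal to one near the origin. This changes nothing on reducible connections, since $\psi$ vanishes on the fixed part. The zero set remains compact, because $\phi$ is proper and $\chi\psi$ takes values in a compact set. The new derivative at the origin is onto, and its kernel is a complex line. So near $[A]$ the new zero set is $\mathbb C/S^1$, a half-open interval with endpoint $[A]$. Do this at each reducible point, using disjoint neighborhoods.

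The points of the zero set at which transversality fails now form a compact set of irreducible connections. Choose finitely many sections that span the cokernels along this set. We take each to be a cutoff function times a constant vector, supported in a small ball of irreducible connections on which the section is proper. Adding a generic small linear combination of them makes the section transverse, by Sard's theorem, and keeps the zero set compact.

The resulting zero set is a compact $1$-manifold whose boundary consists of the reducible points of $\MM$. By Proposition \ref{prop:reducible} the number of these is odd, which is impossible.
\end{proof}

\section{Examples and applications}\label{sec:examples}

In this section we describe two sources of blocks, and use them to prove Proposition \ref{prop:whitehead}.

\subsection{Two kinds of blocks}

\begin{example}\label{ex:simply}
A compact simply connected $4$-manifold $B$ gives a block, by taking $C$ to be the complement of a collar. For instance, the $+1$--trace of $T_{p,q}$ has boundary $-\Sigma(p,q,pq-1)$. By Theorem \ref{thm:main}, its block has $n(B,C)\geq pq$. So the bound in that theorem must depend on the blocks.
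\end{example}

For each knot $K$, fix a compact simply connected $4$-manifold $N_K$ bounded by the double branched cover $\Sigma_2(K)$. Let $n(K)$ be the larger of the numbers assigned to the blocks given by $N_K$ and $\overline{N_K}$.

The blocks of the second kind come from the outside of a topological ball.

\begin{lemma}\label{le:outside}
Let $Z$ be a compact piece of an exotic $\R^4$. Then $Z$ embeds in a closed simply connected $4$-manifold $N$ that contains a simply connected open set $O$, disjoint from $Z$, and a block $(B,C)$ with $B\subset O$, such that $H_2(C;\Z)\to H_2(N;\Z)$ is onto.
\end{lemma}

\begin{proof}
Identify the exotic $\R^4$ with $\R^4$ by a homeomorphism, and let $Q$ be a closed round ball whose interior contains $Z$. Choose a compact piece $Z'$ whose interior contains $Q$, and form the double of $Z'$. The boundary of $Q$ is a bicollared topological $3$-sphere. So deleting $Q$ from a closed $4$-manifold that contains it changes neither $\pi_1$ nor $H_2$.

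We can therefore kill the fundamental group of the double by surgery on smooth circles disjoint from $Q$. Call the result $N$, and put $O=N\minus Q$. Then $O$ is simply connected and $H_2(O;\Z)\cong H_2(N;\Z)$. Choose a compact connected smooth $C\subset O$ of codimension zero that contains cycles generating $H_2(O;\Z)$. Finally, choose a larger such submanifold $B\subset O$ that contains null-homotopies of finitely many generators of $\pi_1(C)$.
\end{proof}

Note that $b^\pm(C)=b^\pm(N)$. We define $n(Z)=\max\{n(B,C),n(\overline B,\overline C)\}$.

\begin{lemma}\label{le:cover}
If $K\in\Sl_Z$, then $\Sigma_2(K)$ bounds a compact connected $4$-manifold $W_0$ such that $H_1(W_0;\Z/2)=0$ and $b^+(W_0)$ is carried by a nonempty collection of copies of $(B,C)$ and $(\overline B,\overline C)$.
\end{lemma}

\begin{proof}
The conclusion is unaffected by reversing the orientation of $W_0$, as the proof will show that the same blocks carry $b^-(W_0)$. So we need not distinguish $K$ from its mirror image.

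Suppose $K$ bounds a disk $\Delta$ in $Z_\ell\minus\Int D^4$. Form $N_\ell=\#^\ell(N\conn\overline N)$ by taking connected sums inside the copies of $Z$. Then $N_\ell$ contains $Z_\ell$, together with $2\ell$ disjoint copies of $O$ or $\overline O$ in its complement. Put $N^\circ=N_\ell\minus\Int D^4$. The group $H_2(N^\circ;\Z)$ is generated by cycles disjoint from $\Delta$. Hence $H_1(N^\circ\minus\Delta;\Z)\cong\Z$, generated by a meridian. Let $W_0$ be the double cover of $N^\circ$ branched along $\Delta$.

We recall the usual argument that $H_1(W_0;\Z/2)=0$. Let $t$ generate the deck group of the infinite cyclic cover of $N^\circ\minus\Delta$. By the Milnor exact sequence, $t-1$ is onto on the first homology of this cover with $\Z/2$ coefficients. Hence so is $t^2-1=(t-1)^2$. It follows that the mod $2$ first homology of the unbranched double cover is generated by the lifted meridian, which dies in $W_0$.

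In particular $b_1(W_0)=b_3(W_0)=0$. From $\chi(W_0)=2\chi(N^\circ)-1$ we get $b_2(W_0)=2b_2(N_\ell)$. The cover is trivial over each copy of $O$, so $W_0$ contains $4\ell$ disjoint blocks. Their homology classes are mutually orthogonal. Their values of $b^+$ add up to $2b^+(N_\ell)$, and their values of $b^-$ add up to $2b^-(N_\ell)$. These are lower bounds for $b^+(W_0)$ and $b^-(W_0)$ whose sum is $b_2(W_0)$, so both are equalities.
\end{proof}

\subsection{Whitehead doubles}
Let $J=T_{p,q}$, which is a reversible knot. By \cite{MO} and \cite{Moser},
\[
Y:=\Sigma_2(\Wh_{p,q})=S^3_{1/2}(J\conn J),\qquad S^3_{1/2}(J)=-\Sigma(p,q,2pq-1).
\]
We need two definite manifolds, of the kind used in \cite{CG,HK}.

\begin{lemma}\label{le:definite}
There are negative definite $4$-manifolds $W'$ and $W''$, with vanishing first homology, such that
\[
\partial W'=-Y\sqcup-\Sigma(p,q,2pq-1)\qquad\text{and}\qquad\partial W''=-Y.
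\]
\end{lemma}

\begin{proof}
The second summand of $J\conn J$ can be unknotted by changing positive crossings to negative ones. These changes are realized by $-1$--surgeries on an unlink whose components have linking number zero with $J\conn J$. Attach the corresponding $2$-handles to $Y\times[0,1]$. The result is a cobordism $W'$ from $Y$ to $S^3_{1/2}(J)$, with intersection form $\bigoplus\gen{-1}$.

Next, $Y$ bounds the $2$-handlebody given by $J\conn J$ with framing $1$ and a meridian with framing $2$. Its intersection form $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$ is positive definite. Let $W''$ be this manifold with the opposite orientation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:whitehead}]
Suppose $c\neq0$. As $\Sl_Z$ is a subgroup, we may assume $c>0$. Let $K$ be the connected sum representing $c\Wh_{p,q}+\sum_jc_jK_j$, and let $W_0$ be given by Lemma \ref{le:cover}. Its boundary is the connected sum of $c$ copies of $Y$ and, for each $j$, $|c_j|$ copies of $\pm\Sigma_2(K_j)$. Attach $3$-handles to make this connected sum into a disjoint union. This changes neither the first homology nor the intersection form.

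Glue $W'$ to one copy of $Y$, and a copy of $W''$ to each of the other $c-1$. Cap off each copy of $\pm\Sigma_2(K_j)$ with $N_{K_j}$ or $\overline{N_{K_j}}$, as the orientation requires. We obtain a connected manifold $W$ with
\[
\partial W=-\Sigma(p,q,2pq-1).
\]
Each gluing takes place along a separating $\Z/2$--homology sphere. So $H_1(W;\Z/2)=0$, and the rational intersection form of $W$ is the direct sum of those of the parts.

The manifolds $W'$ and $W''$ depend on $p$ and $q$, but they contribute nothing to $b^+(W)$. Thus $b^+(W)$ is carried by copies of $(B,C)$, of $(\overline B,\overline C)$, and of the blocks given by $N_{K_j}$ and $\overline{N_{K_j}}$. Theorem \ref{thm:main}, with $k=2$, gives
\[
pq\leq\max\{n(Z),n(K_1),\dots,n(K_m)\},
\]
contrary to the hypothesis.
\end{proof}

\begin{thebibliography}{CHL11}

\bibitem[CG88]{CG} T.~D. Cochran and R.~E. Gompf, \emph{Applications of Donaldson's theorems to classical knot concordance, homology $3$-spheres and property P}, Topology \textbf{27} (1988).

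\bibitem[CHL11]{CHL} T.~D. Cochran, S.~Harvey and C.~Leidy, \emph{Primary decomposition and the fractal nature of knot concordance}, Math. Ann. \textbf{351} (2011).

\bibitem[Dae20]{Daemi} A.~Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. \textbf{169} (2020).

\bibitem[DW59]{DW} A.~Dold and H.~Whitney, \emph{Classification of oriented sphere bundles over a $4$-complex}, Ann. of Math. \textbf{69} (1959).

\bibitem[Don83]{Donaldson} S.~K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983).

\bibitem[DK90]{DK} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[End95]{Endo} H.~Endo, \emph{Linear independence of topologically slice knots in the smooth cobordism group}, Topology Appl. \textbf{63} (1995).

\bibitem[FS85]{FS} R.~Fintushel and R.~J. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. \textbf{122} (1985).

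\bibitem[FQ90]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[FT86]{FT} M.~H. Freedman and L.~R. Taylor, \emph{A universal smoothing of four-space}, J. Differential Geom. \textbf{24} (1986).

\bibitem[Fur90]{Furuta} M.~Furuta, \emph{Homology cobordism group of homology $3$-spheres}, Invent. Math. \textbf{100} (1990).

\bibitem[Gom85]{Gompf} R.~E. Gompf, \emph{An infinite set of exotic $\R^4$'s}, J. Differential Geom. \textbf{21} (1985).

\bibitem[GS99]{GS} R.~E. Gompf and A.~I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, American Mathematical Society, 1999.

\bibitem[Hed07]{Hedden} M.~Hedden, \emph{Knot Floer homology of Whitehead doubles}, Geom. Topol. \textbf{11} (2007).

\bibitem[HK12]{HK} M.~Hedden and P.~Kirk, \emph{Instantons, concordance, and Whitehead doubling}, J. Differential Geom. \textbf{91} (2012).

\bibitem[HP21]{HP} M.~Hedden and J.~Pinz\'on-Caicedo, \emph{Satellites of infinite rank in the smooth concordance group}, Invent. Math. \textbf{225} (2021).

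\bibitem[IL93]{IL} T.~Iwaniec and A.~Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. \textbf{125} (1993).

\bibitem[KS26]{KS} V.~Krushkal and R.~Stees, \emph{Relative knot concordance}, arXiv:2610.19467.

\bibitem[MO07]{MO} C.~Manolescu and B.~Owens, \emph{A concordance invariant from the Floer homology of double branched covers}, Int. Math. Res. Not. (2007).

\bibitem[Mos71]{Moser} L.~Moser, \emph{Elementary surgery along a torus knot}, Pacific J. Math. \textbf{38} (1971).

\bibitem[NZ85]{NZ} W.~D. Neumann and D.~Zagier, \emph{A note on an invariant of Fintushel and Stern}, Geometry and topology, Lecture Notes in Math. 1167, Springer, 1985.

\bibitem[NST24]{NST} Y.~Nozaki, K.~Sato and M.~Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[OS03]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol. \textbf{7} (2003).

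\bibitem[Tau84]{Taubes} C.~H. Taubes, \emph{Self-dual connections on $4$-manifolds with indefinite intersection matrix}, J. Differential Geom. \textbf{19} (1984).

\bibitem[Tay97]{Taylor} L.~R. Taylor, \emph{An invariant of smooth $4$-manifolds}, Geom. Topol. \textbf{1} (1997).

\bibitem[Uhl82]{Uhlenbeck} K.~K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982).

\end{thebibliography}

\end{document}
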